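\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\cE{\mathcal{E}}
\def\cD{\mathcal{D}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}

\title{The Riesz kernel near order zero on the boundary of a hyperbolic group:\\ positivity and complementary series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every non-elementary hyperbolic group has a complementary series. Earlier constructions of these representations assume that the Knapp--Stein (Riesz) operator on the boundary is positive. We show that it is positive whenever its order is small, on the boundary of every strongly hyperbolic model of the group and, more generally, on every compact Ahlfors regular space. The proof expands the operator at order zero, where the logarithmic Laplacian appears, and does so one scale at a time. The resulting unitary representations are irreducible and not tempered, and they converge to the quasi-regular boundary representation. We also show that they generate the compact operators, that they are tempered modulo the compact operators, and that their weak equivalence class determines both the order and the metric on the group, up to scaling and a bounded error.

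\medskip
\noindent\textbf{Keywords:} complementary series, hyperbolic groups, logarithmic Laplacian, conformal covariance.

\noindent\textbf{MSC2020:} 22D10, 20F67 (primary), 43A35, 31E05, 46L05 (secondary).
\end{abstract}

\section{Introduction}

The complementary series of a simple Lie group of rank one is built from a conformally covariant integral operator on the boundary of its symmetric space \cite{KS71,K69}. For the M\"obius group of $\mathbb S^N$, this operator has kernel $|\xi-\eta|^{-(N-2s)}$ and it is a multiple of the inverse of the conformal fractional Laplacian. It defines an invariant inner product because its eigenvalues on spherical harmonics are positive. Free groups admit a parallel construction \cite{FP83}. The same formulas make sense for an arbitrary hyperbolic group, but then the boundary is typically a fractal and there is nothing to diagonalize. Whether the operator is still positive is the question that we answer here.

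Let us fix the setting. A metric space $(X,d_X)$ is \emph{strongly hyperbolic} if its Gromov products satisfy
\[
e^{-(x|y)_o}\le e^{-(x|z)_o}+e^{-(z|y)_o}\qquad\text{for all }x,y,z,o\in X.
\]
Let $\Gamma$ be a non-elementary hyperbolic group. A \emph{model} of $\Gamma$ is a proper, roughly geodesic, strongly hyperbolic space $X$ on which $\Gamma$ acts isometrically, properly, and cocompactly. Every such group has models: one can take $\Gamma$ itself with a suitable multiple of Mineyev's metric or of a Green metric. A CAT$(-1)$ space with a geometric action is also a model; see \cite{M07,NS16}.

Fix $o\in X$ and write $|g|:=d_X(o,go)$. The Gromov boundary $Z$ of $X$ carries the metric $d(\xi,\eta):=e^{-(\xi|\eta)_o}$. Let $Q>0$ be its Hausdorff dimension and let $\nu$ be the $Q$-dimensional Hausdorff measure, normalized so that $\nu(Z)=1$. The group acts by M\"obius maps, that is,
\begin{equation}\label{mob}
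d(g\xi,g\eta)^2=|g'|(\xi)\,|g'|(\eta)\,d(\xi,\eta)^2,\qquad \nu(gA)=\int_A|g'|^Q\,d\nu,
\end{equation}
where $|g'|$ is a positive Lipschitz function on $Z$; see \cite{N13,NS16}. For $s\in\mathbb R$, we have a representation of $\Gamma$ on $L^2(Z):=L^2(Z,\nu)$ given by
\[
\pi_s(g)f:=|(g^{-1})'|^{\frac Q2+s}\,f\circ g^{-1}.
\]
The representation $\pi_0$ is unitary and \emph{tempered}, meaning that it is weakly contained in the regular representation $\lambda$. It is irreducible by the work of Bader and Muchnik \cite{BM11} and Garncarek \cite{G14}. For $0<s<Q/2$, the \emph{Riesz operator} and the \emph{Riesz form} are
\begin{equation}\label{riesz}
I_sf(\xi):=\int_Z\frac{f(\eta)}{d(\xi,\eta)^{Q-2s}}\,d\nu(\eta),\qquad B_s(f,h):=\int_Z I_sf\;\overline h\,d\nu .
\end{equation}
A change of variables and \eqref{mob} give the conformal law
\begin{equation}\label{law}
B_s(\pi_s(g)f,\pi_s(g)h)=B_s(f,h),\qquad I_s\,\pi_s(g)=\pi_{-s}(g)\,I_s .
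\end{equation}
Thus $\pi_s$ gives rise to a unitary representation as soon as $B_s$ is positive.

Representations of this kind have been studied by Boucher \cite{Bo20} and by Boyer and Picaud \cite{BP22}. In particular, it is shown in \cite{BP22} that they are irreducible \emph{under the assumption} that $I_s$ is positive. The assumption is satisfied for every $s\in(0,Q/2)$ if $d_X$ is conditionally of negative type, by Schoenberg's theorem, but this forces $\Gamma$ to have the Haagerup property. It is also satisfied on an initial interval if $X$ is a symmetric space of rank one \cite{K69}. For a general hyperbolic group, Boucher and \v Spakula \cite{BS23} obtained uniformly bounded representations on Sobolev spaces of the boundary. To our knowledge, it has remained open in this generality whether $I_s$ is positive for even one value of $s\in(0,Q/2)$. Our main result settles this.

\begin{theorem}\label{main}
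Let $\Gamma$ be a non-elementary hyperbolic group and let $X$ be a model of $\Gamma$. There is $s_0\in(0,Q/2)$ such that, for every $s\in(0,s_0]$, the form $B_s$ is positive definite on $L^2(Z)$. Let $\cH_s$ be the completion of $L^2(Z)$ with respect to $B_s$. Then
\begin{itemize}
\item[(i)] $\pi_s$ extends to an irreducible unitary representation of $\Gamma$ on $\cH_s$;
\item[(ii)] this representation is not tempered, and the function $\Phi_s(g):=B_s(\pi_s(g)1,1)/B_s(1,1)$ satisfies
\[
C_s^{-1}e^{-(\frac Q2-s)|g|}\le\Phi_s(g)\le C_s\,e^{-(\frac Q2-s)|g|}\qquad\text{for all }g\in\Gamma\text{ and some }C_s>1;
\]
\item[(iii)] for $g\in\Gamma$ and Lipschitz functions $f,h$ on $Z$,
\[
\lim_{s\to0^+}\frac{B_s(\pi_s(g)f,h)}{B_s(1,1)}=\int_Z\pi_0(g)f\;\overline h\,d\nu .
\]
\end{itemize}
\end{theorem}

The theorem applies, in particular, to all non-elementary hyperbolic groups with property (T). For these groups some restriction on $s$ is necessary; see Remark~\ref{T:rmk}. Since $Q$ is also the exponential growth rate of $\Gamma$ with respect to $|\cdot|$, the functions $\Phi_s$ give the following statement, in which the boundary no longer appears.

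\begin{corollary}\label{pd:cor}
There is $p_0>2$ such that, for every $p\in(2,p_0]$, the function $e^{-Q|g|/p}$ is comparable to a positive definite function on $\Gamma$. The latter is a coefficient of an irreducible unitary representation, and it belongs to $\ell^q(\Gamma)$ if and only if $q>p$.
\end{corollary}

Our starting point is the paper of Fern\'andez and Salda\~na \cite{FS25}. Following the Euclidean work of Chen and Weth \cite{CW19}, they treat the order of the conformal fractional Laplacian on $\mathbb S^N$ as a variable and expand at zero. The leading term is the identity, and the next one is the conformal logarithmic Laplacian, an explicit singular integral with kernel $|\xi-\eta|^{-N}$. Unlike the eigenvalue computation, this expansion does not need any symmetry. For the Riesz form it reads
\begin{equation}\label{exp}
B_s(f,h)=\int_Z m_s\,f\,\overline h\,d\nu-\cE_s(f,h),
\end{equation}
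where $m_s:=I_s1$ and
\[
\cE_s(f,h):=\frac12\iint_{Z\times Z}\frac{(f(\xi)-f(\eta))\overline{(h(\xi)-h(\eta))}}{d(\xi,\eta)^{Q-2s}}\,d\nu(\xi)\,d\nu(\eta).
\]
As $s\to0^+$, the function $m_s$ is of size $1/s$, while $\cE_s$ tends to the form $\cE_0$ of the logarithmic Laplacian of $Z$, studied in \cite{GM25,BS24}. Hence $B_s(f,f)>0$ if $f\neq0$ is Lipschitz and $s$ is small \emph{depending on $f$}. This is not enough, because $\cE_0$ is unbounded and, for a fixed $s$, the two terms in \eqref{exp} cancel to leading order at high frequencies. We therefore split the kernel into scales and apply \eqref{exp} at each scale only to the part of $f$ that is coarser than that scale. The logarithmic term then becomes a remainder, uniformly in $f$.

This argument does not use the group, and it yields a result on metric spaces. For $0<s<1$, let $W^s(Z)$ be the space of those $u\in L^2(Z)$ for which
\[
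\|u\|_{W^s}^2:=\int_Z|u|^2\,d\nu+\iint_{Z\times Z}\frac{|u(\xi)-u(\eta)|^2}{d(\xi,\eta)^{Q+2s}}\,d\nu(\xi)\,d\nu(\eta)<\infty,
\]
and let $W^{-s}(Z)$ be the completion of $L^2(Z)$ in the dual norm.

\begin{theorem}\label{pos}
Let $(Z,d)$ be a compact metric space of diameter at most $1$, and let $\nu$ be a Borel probability measure such that, for some $Q>0$ and $C_0\geq1$,
\begin{equation}\label{AR}
C_0^{-1}r^Q\le\nu(B(\xi,r))\le C_0r^Q\qquad\text{for all }\xi\in Z,\ 0<r\le1.
\end{equation}
There is $s_0>0$, depending only on $Q$ and $C_0$, with the following property. For $s\in(0,s_0]$, the form $B_s$ in \eqref{riesz} is positive definite on $L^2(Z)$, the norm $B_s(f,f)^{1/2}$ is equivalent to the norm of $W^{-s}(Z)$, and $I_s$ extends to an isomorphism from $W^{-s}(Z)$ onto $W^s(Z)$.
\end{theorem}

By Theorem~\ref{pos} and \eqref{law}, the inverse $I_s^{-1}:W^s(Z)\to W^{-s}(Z)$ is a positive operator of order $2s$ that intertwines $\pi_{-s}$ and $\pi_s$. It is a conformal fractional Laplacian on the boundary of the group. In particular, for $s\le s_0$, the uniformly bounded representation $\pi_{-s}$ on $W^s(Z)$ from \cite{BS23} is unitarizable.

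Next we locate the new representations in the unitary dual. From now on, $\pi_s$ with $s\in(0,s_0]$ is regarded as a unitary representation on $\cH_s$. We write $C^*_{\pi_s}(\Gamma)$ for the $C^*$-algebra that it generates, $C^*_r(\Gamma)$ for the reduced $C^*$-algebra, and $\cK(\cH_s)$ for the compact operators.

\begin{theorem}\label{cpt}
For $s\in(0,s_0]$, the algebra $C^*_{\pi_s}(\Gamma)$ contains $\cK(\cH_s)$, and the essential norm satisfies
\begin{equation}\label{ess}
\|\pi_s(\sigma)\|_{\rm ess}\le\|\lambda(\sigma)\|\qquad\text{for all }\sigma\in\mathbb C[\Gamma].
\end{equation}
If $\Gamma$ has no nontrivial finite normal subgroup, then $C^*_{\pi_s}(\Gamma)/\cK(\cH_s)\cong C^*_r(\Gamma)$.
\end{theorem}

The unitary class of $\pi_0$ determines the metric up to scaling and a bounded error \cite{BM11,G14}. Its weak equivalence class carries no such information, since $\pi_0$ is tempered. For $s>0$ the situation is more rigid.

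\begin{theorem}\label{rigid}
Let $X$ and $X'$ be models of $\Gamma$, and mark with a prime the objects associated with $X'$. For $s\in(0,s_0]$ and $s'\in(0,s_0']$, the following are equivalent:
\begin{itemize}
\item[(a)] $\pi'_{s'}$ is weakly contained in $\pi_s$;
\item[(b)] $\pi'_{s'}$ and $\pi_s$ are unitarily equivalent;
\item[(c)] $s/Q=s'/Q'$ and $\sup_{g\in\Gamma}\big|\,Q|g|-Q'|g|'\,\big|<\infty$.
\end{itemize}
\end{theorem}

Two comments are in order. The first concerns the origin of the tools. The proof of Theorem~\ref{pos} uses Christ's dyadic cubes \cite{C90} and almost orthogonality. The closest analytic result that we know is due to Gatto, Segovia, and V\'agi \cite{GSV96}. They show that a fractional integral composed with a fractional derivative of the same small order is invertible on spaces of homogeneous type, with kernels built from an auxiliary quasi-distance. Here the kernel cannot be modified, since \eqref{law} would be lost. Once positivity is known, irreducibility is a theorem of Boyer and Picaud \cite{BP22}, and decay estimates like the one in Theorem~\ref{main}(ii) go back to Boyer \cite{B18}. We include short proofs, based on the averaging method of \cite{BM11}, because we need the intermediate steps. Covariant representations of $C(Z)$ modulo compact operators appear in the work of Emerson and Nica \cite{EN18}, and quasi-regular representations that generate the compact operators are studied by Bekka and Kalantar \cite{BK20}.

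The second comment concerns the scope. We do not determine the largest admissible $s_0$. Moreover, word metrics are in general not strongly hyperbolic, even after rescaling, and our results do not cover them.

In Section~\ref{form:sec} we establish the positivity of the Riesz form. Section~\ref{fun:sec} identifies the Hilbert space, completes the proof of Theorem~\ref{pos}, and contains a commutator estimate. Theorem~\ref{main} and Corollary~\ref{pd:cor} are shown in Section~\ref{rep:sec}, and Theorems~\ref{cpt} and~\ref{rigid} in Section~\ref{rig:sec}.

\section{The Riesz form on a regular space and its properties}\label{form:sec}

In this section and the next, $(Z,d,\nu)$ is as in Theorem~\ref{pos}. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(Z)$. Positive constants $c,C$ depend only on $Q$ and $C_0$, and $C_s$ may also depend on $s$.

We use the following form of \cite[Theorem 11]{C90}. There are constants $\delta\in(0,1)$, $\tau>0$, and $C_1\geq1$, depending only on $Q$ and $C_0$, and finite families $\cD_k$, $k\geq0$, of disjoint open sets called \emph{cubes}. Each family covers $Z$ up to a null set, each cube of $\cD_{k+1}$ is contained in a cube of $\cD_k$, and every $R\in\cD_k$ satisfies
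\begin{align}
&\operatorname{diam}R\le C_1\delta^k,\qquad \nu(R)\ge C_1^{-1}\delta^{Qk},\label{cube}\\
&\nu\big(\{\xi\in R:\operatorname{dist}(\xi,Z\setminus R)\le t\delta^k\}\big)\le C_1t^\tau\nu(R)\qquad\text{for all }t>0.\label{thin}
\end{align}
We may and do take $\cD_0=\{Z\}$.

Let $E_k$ be the orthogonal projection onto the functions that are constant on the cubes of $\cD_k$. Set $\Delta_0:=E_0$ and $\Delta_j:=E_j-E_{j-1}$ for $j\geq1$. These are mutually orthogonal projections of finite rank. Their sum is the identity, by \eqref{cube} and the density of continuous functions. Define
\[
\|f\|_{(t)}^2:=\sum_{j\ge0}\delta^{-2tj}\|\Delta_jf\|^2\quad\text{for }t\in\mathbb R,\qquad
\theta:=\tfrac12\min\{\tau,1\},\qquad s_1:=\min\{\tfrac\theta2,\tfrac Q4\}.
\]
Until the end of Section~\ref{fun:sec} we assume that $0<s\le s_1$. Note that $s_1\le\frac14$ and that $cs\le1-\delta^{2s}\le Cs$.

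We first split the kernel. Let $\kappa_k(t):=\max\{t,\delta^k\}^{2s-Q}$, and put
\[
a_0:=1,\qquad a_k(\xi,\eta):=\delta^{-2sk}(\kappa_k-\kappa_{k-1})(d(\xi,\eta))\quad\text{for }k\geq1.
\]
Since $d\le1$, we have
\begin{equation}\label{split}
d(\xi,\eta)^{2s-Q}=\sum_{k\ge0}\delta^{2sk}a_k(\xi,\eta)\qquad\text{for }\xi\ne\eta.
\end{equation}
The kernel $a_k$ is symmetric, it is Lipschitz in each variable with constant $Q\delta^{-(Q+1)k}$, and
\begin{equation}\label{ak}
(1-\delta^{Q/2})\,\delta^{-Qk}\,1_{\{d\le\delta^k\}}\le a_k\le\delta^{-Qk}\,1_{\{d\le\delta^{k-1}\}}.
\end{equation}
Let $A_k$ be the integral operator with kernel $a_k$ and let $\mu_k:=A_k1$. By \eqref{AR}, \eqref{split}, and \eqref{ak},
\begin{equation}\label{mu}
c\le\mu_k\le C,\qquad \frac cs\le m_s\le\frac Cs,\qquad I_s=\sum_{k\ge0}\delta^{2sk}A_k.
\end{equation}
The series converges in operator norm on $L^2(Z)$ and on $L^\infty(Z)$. In particular, $I_s$ maps bounded functions to continuous ones. The version of \eqref{exp} at the scale $\delta^k$ is
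\begin{equation}\label{expk}
\langle A_ku,u\rangle=\int_Z\mu_k|u|^2\,d\nu-D_k(u),\qquad D_k(u):=\frac12\iint a_k(\xi,\eta)|u(\xi)-u(\eta)|^2\,d\nu\,d\nu .
\end{equation}
Observe that $D_k^{1/2}$ is a seminorm and that $D_k(u)\le C\|u\|^2$. For $s=0$, the forms $D_k$ add up to the logarithmic form $\cE_0$.

The next lemma says that $D_k$ is small on coarse functions.

\begin{lemma}\label{low}
If $0\le j\le k$ and $u=E_ju$, then $D_k(u)^{1/2}\le C\delta^{\theta(k-j)}\|u\|$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the union, over $R\in\cD_j$, of the sets $\{\xi\in R:\operatorname{dist}(\xi,Z\setminus R)\le\delta^{k-1}\}$. If $a_k(\xi,\eta)\neq0$ and $\xi,\eta$ lie in different cubes of $\cD_j$, then both points belong to $\Sigma$. Since $|u|$ is constant on each cube, \eqref{thin} gives
\[
D_k(u)\le2\int_\Sigma\mu_k|u|^2\,d\nu\le C\delta^{\tau(k-j)}\|u\|^2.\qedhere
\]
\end{proof}

On the other hand, $A_k$ is small on functions that oscillate at a finer scale. We state this for a class of kernels that is needed again later.

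\begin{lemma}\label{high}
Let $k\ge0$ and $\Lambda>0$. Let $b$ be a kernel with $|b|\le\Lambda\delta^{-Qk}1_{\{d\le\delta^{k-1}\}}$ that is Lipschitz in each variable with constant $\Lambda\delta^{-(Q+1)k}$. Then the associated operator $T$ satisfies
\[
\|T\Delta_j\|+\|\Delta_jT\|\le C\Lambda\,\delta^{(j-k)_+}\qquad\text{for all }j\ge0.
\]
\end{lemma}

\begin{proof}
Schur's test and \eqref{AR} give $\|T\|\le C\Lambda$, which covers $j\le k$. Let $j>k$ and choose a point $\eta_R$ in each $R\in\cD_{j-1}$. The function $\Delta_jf$ has mean zero on these cubes, so
\[
T\Delta_jf(\xi)=\sum_{R\in\cD_{j-1}}\int_R\big(b(\xi,\eta)-b(\xi,\eta_R)\big)\Delta_jf(\eta)\,d\nu(\eta).
\]
By \eqref{cube}, the new kernel is bounded by $C\Lambda\delta^{j-k}\delta^{-Qk}$ and it vanishes unless $d(\xi,\eta)\le C\delta^k$. Another application of Schur's test bounds $T\Delta_j$. The adjoint of $T$ satisfies the same hypotheses, and this bounds $\Delta_jT$.
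\end{proof}

We can now prove the expansion at order zero with a remainder that is uniform in $f$.

\begin{proposition}\label{key}
For $0<s\le s_1$ and $f\in L^2(Z)$,
\begin{equation}\label{keyest}
\Big|B_s(f,f)-\sum_{k\ge0}\delta^{2sk}\int_Z\mu_k|E_kf|^2\,d\nu\Big|\le\frac{C}{\sqrt s}\,\|f\|^2_{(-s)}.
\end{equation}
Consequently, there is $s_0\in(0,s_1]$, depending only on $Q$ and $C_0$, such that
\begin{equation}\label{coercive}
\frac cs\,\|f\|^2_{(-s)}\le B_s(f,f)\le\frac Cs\,\|f\|^2_{(-s)}\qquad\text{for all }s\in(0,s_0],\ f\in L^2(Z).
\end{equation}
\end{proposition}

\begin{proof}
Set $e_k:=\sum_{j\ge0}\delta^{\theta|j-k|}\|\Delta_jf\|$. Fix $k$ and write $f=u+v$ with $u:=E_kf$. By \eqref{expk},
\[
\langle A_kf,f\rangle-\int_Z\mu_k|u|^2\,d\nu=-D_k(u)+2\operatorname{Re}\langle A_kv,u\rangle+\langle A_kv,v\rangle .
\]
Since $u=\sum_{j\le k}\Delta_jf$, Lemma~\ref{low} gives $D_k(u)\le Ce_k^2$. Since $v=\sum_{j>k}\Delta_jf$, Lemma~\ref{high} gives $\|A_kv\|\le Ce_k$ and
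\[
|\langle A_kv,v\rangle|\le C\sum_{i,j>k}\delta^{\max\{i,j\}-k}\|\Delta_if\|\,\|\Delta_jf\|\le C\Big(\sum_{j>k}\delta^{\frac{j-k}2}\|\Delta_jf\|\Big)^2\le Ce_k^2,
\]
where we used $\theta\le\frac12$. Therefore
\begin{equation}\label{onescale}
\Big|\langle A_kf,f\rangle-\int_Z\mu_k|E_kf|^2\,d\nu\Big|\le C\big(\|E_kf\|\,e_k+e_k^2\big).
\end{equation}

The two quantities on the right behave differently when we sum over $k$. We have
\[
\delta^{sk}e_k\le\sum_{j\ge0}\delta^{(\theta-s)|j-k|}\,\delta^{sj}\|\Delta_jf\|
\]
and $\theta-s\ge\theta/2$. By Young's convolution inequality,
\begin{equation}\label{sum1}
\sum_{k\ge0}\delta^{2sk}e_k^2\le C\|f\|_{(-s)}^2,
\end{equation}
with $C$ independent of $s$. In contrast, by orthogonality,
\begin{equation}\label{sum2}
\sum_{k\ge0}\delta^{2sk}\|E_kf\|^2=\sum_{j\ge0}\|\Delta_jf\|^2\sum_{k\ge j}\delta^{2sk}=\frac{\|f\|^2_{(-s)}}{1-\delta^{2s}}.
\end{equation}
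Multiply \eqref{onescale} by $\delta^{2sk}$ and sum over $k$. The Cauchy--Schwarz inequality, \eqref{sum1}, and \eqref{sum2} yield \eqref{keyest}.

Finally, by \eqref{mu} and \eqref{sum2}, the sum in \eqref{keyest} lies between $cs^{-1}\|f\|^2_{(-s)}$ and $Cs^{-1}\|f\|^2_{(-s)}$. For small $s$ it is thus at least twice the right-hand side of \eqref{keyest}, and \eqref{coercive} follows.
\end{proof}

\section{Functional setting for the representations}\label{fun:sec}

\subsection{An equivalence of norms}

\begin{lemma}\label{norms}
For $u\in L^2(Z)$, we have $C_s^{-1}\|u\|_{(s)}\le\|u\|_{W^s}\le C_s\|u\|_{(s)}$.
\end{lemma}

\begin{proof}
By \eqref{ak}, $d^{-Q-2s}\le C\sum_k\delta^{-2sk}a_k$ off the diagonal. Hence
\[
\|u\|_{W^s}^2\le\|u\|^2+C\sum_{k\ge0}\delta^{-2sk}D_k(u).
\]
By Lemma~\ref{low},
\[
\delta^{-sk}D_k(u)^{1/2}\le C\sum_{j\le k}\delta^{(\theta-s)(k-j)}\delta^{-sj}\|\Delta_ju\|+C\sum_{j>k}\delta^{s(j-k)}\delta^{-sj}\|\Delta_ju\|,
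\]
and Young's inequality gives the upper bound. For the lower bound, \eqref{cube} implies that
\begin{align*}
\|\Delta_{k+1}u\|^2\le\|u-E_ku\|^2&=\sum_{R\in\cD_k}\frac1{2\nu(R)}\iint_{R\times R}|u(\xi)-u(\eta)|^2\,d\nu\,d\nu\\
&\le C\delta^{-Qk}\iint_{\{d\le C_1\delta^k\}}|u(\xi)-u(\eta)|^2\,d\nu\,d\nu .
\end{align*}
Multiply by $\delta^{-2sk}$ and sum over $k$. The sum of $\delta^{-(Q+2s)k}$ over those $k$ with $C_1\delta^k\ge d(\xi,\eta)$ is at most $Cd(\xi,\eta)^{-Q-2s}$, which gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pos}]
Let $s\in(0,s_0]$, with $s_0$ as in Proposition~\ref{key}. Positive definiteness follows from \eqref{coercive}. The norms $\|\cdot\|_{(s)}$ and $\|\cdot\|_{(-s)}$ are dual to each other under the pairing of $L^2(Z)$. By Lemma~\ref{norms} and \eqref{coercive}, $B_s$ therefore extends to an inner product on $W^{-s}(Z)$ that induces an equivalent norm, and the dual of this space is $W^s(Z)$. By the Riesz representation theorem, $f\mapsto B_s(f,\cdot)$ is an isomorphism from $W^{-s}(Z)$ onto $W^s(Z)$. On $L^2(Z)$ this map is $I_s$.
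\end{proof}

From now on $s\le s_0$, and $\cH_s$ is the space $W^{-s}(Z)$ with the inner product $B_s$. We record two consequences:
\begin{equation}\label{inj}
L^\infty(Z)\text{ is dense in }\cH_s,\qquad I_s:\cH_s\to L^2(Z)\text{ is bounded and injective}.
\end{equation}

\subsection{A compact commutator}

Let $M_\varphi$ denote multiplication by a function $\varphi$.

\begin{proposition}\label{comm}
If $\varphi$ is Lipschitz on $Z$, then $M_\varphi$ extends to a bounded operator on $\cH_s$, and $M_\varphi-M_{\overline\varphi}^{\,*}$ is compact. Here the adjoint is taken in $\cH_s$.
\end{proposition}

\begin{proof}
In this proof the constants may depend on $\varphi$. We have
\[
|(\varphi u)(\xi)-(\varphi u)(\eta)|\le C|u(\xi)-u(\eta)|+Cd(\xi,\eta)|u(\eta)|,
\]
and $\sup_\eta\int_Z d(\xi,\eta)^{2-Q-2s}d\nu(\xi)<\infty$ by \eqref{AR}. Thus Lipschitz functions are bounded multipliers of $W^s(Z)$ and, by duality, of $\cH_s$.

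Let $K:=M_\varphi-M_{\overline\varphi}^{\,*}$. For $f,h\in L^2(Z)$, \eqref{split} gives
\[
B_s(Kf,h)=B_s(\varphi f,h)-B_s(f,\overline\varphi h)=\sum_{k\ge0}\delta^{(1+2s)k}\langle T_kf,h\rangle,
\]
where $T_k$ has the kernel $\delta^{-k}(\varphi(\eta)-\varphi(\xi))\,a_k(\xi,\eta)$. Since $|\varphi(\eta)-\varphi(\xi)|\le C\delta^k$ wherever $a_k\neq0$, this kernel satisfies the hypotheses of Lemma~\ref{high} with $\Lambda$ independent of $k$. With $l:=\max\{i,j\}$, we obtain
\[
|B_s(K\Delta_if,\Delta_jh)|\le C\sum_{k\ge0}\delta^{(1+2s)k+(l-k)_+}\|\Delta_if\|\|\Delta_jh\|\le C_s\,\delta^{\frac{i+j}2}\|\Delta_if\|\|\Delta_jh\|.
\]
Summing over $i$ and $j$, and recalling that $s\le\frac14$, we get
\[
|B_s(Kf,h)|\le C_s\|f\|_{(-1/3)}\|h\|_{(-s)}.
\]
Hence $\|K(f-E_nf)\|_{\cH_s}\le C_s\delta^{(\frac13-s)n}\|f\|_{\cH_s}$, and $K$ is the norm limit of the finite rank operators $KE_n$.
\end{proof}

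\section{Complementary series}\label{rep:sec}

Let $X$ be a model of $\Gamma$. From here on, constants may depend on $X$, $o$, and the action. We use the following known facts; see \cite{NS16,N13} for (F1) and \cite{Co93,BHM11} for (F2).
\begin{itemize}
\item[(F1)] The function $\rho(x,y):=e^{-(x|y)_o}$ extends continuously to $X\cup Z$. It satisfies the triangle inequality, it is at most $1$, and it coincides with $d$ on $Z$. For $g\in\Gamma$ and $\xi\in Z$, we have $\rho(go,\xi)\ge e^{-|g|}$ and, by a change of base point,
\begin{equation}\label{der}
|g'|(\xi)=\frac{e^{-|g|}}{\rho(g^{-1}o,\xi)^2},\qquad \rho(go,g\xi)=\frac{e^{-|g|}}{\rho(g^{-1}o,\xi)}.
\end{equation}
\item[(F2)] The measure $\nu$ satisfies \eqref{AR} and is ergodic for the action of $\Gamma$. The number of $g\in\Gamma$ with $|g|\le n$ is comparable to $e^{Qn}$.
\end{itemize}
By (F2), we can fix $L>0$ such that the symmetric sets $S_n:=\{g\in\Gamma:n\le|g|<n+L\}$ satisfy $ce^{Qn}\le\#S_n\le Ce^{Qn}$.

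Let $s_0$ be given by Proposition~\ref{key}, fix $s\in(0,s_0]$, and put
\[
\beta:=\tfrac Q2-s .
\]
By \eqref{law} and Theorem~\ref{pos}, $\pi_s$ extends to a unitary representation on $\cH_s$. By \eqref{inj}, the second identity in \eqref{law} holds on all of $\cH_s$. We also use the following consequence of \eqref{AR}, obtained by summing over dyadic annuli:
\begin{equation}\label{tail}
\int_Z(r+d(\xi,\eta))^{-Q-t}\,d\nu(\eta)\le C_t\,r^{-t}\qquad\text{for }\xi\in Z,\ 0<r\le1,\ t>0.
\end{equation}

\subsection{Matrix coefficients}

For $g\in\Gamma$, let $\xi_g\in Z$ be a point at which $\rho(go,\cdot)$ attains its minimum on $Z$.

\begin{lemma}\label{shadow}
For $g\in\Gamma$ and $\xi\in Z$,
\begin{equation}\label{rho}
c\,\big(e^{-|g|}+d(\xi_g,\xi)\big)\le\rho(go,\xi)\le C\big(e^{-|g|}+d(\xi_g,\xi)\big).
\end{equation}
Moreover, each point of $Z$ belongs to at most $C$ of the balls $B(\xi_g,e^{-n})$, $g\in S_n$.
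\end{lemma}

\begin{proof}
Let $r:=\rho(go,\xi_g)\in[e^{-|g|},1]$. By minimality and the triangle inequality,
\[
\max\{r,\tfrac12d(\xi_g,\xi)\}\le\rho(go,\xi)\le r+d(\xi_g,\xi).
\]
Since $\int_Z|(g^{-1})'|^Qd\nu=1$, it follows from \eqref{der} and \eqref{tail} that
\[
e^{Q|g|}=\int_Z\rho(go,\xi)^{-2Q}d\nu(\xi)\le Cr^{-Q}.
\]
Thus $r\le Ce^{-|g|}$, which proves \eqref{rho}. If the balls associated with $g_1,g_2\in S_n$ intersect, then $\rho(g_1o,g_2o)\le Ce^{-n}$. Hence
\[
d_X(g_1o,g_2o)=|g_1|+|g_2|+2\ln\rho(g_1o,g_2o)\le C,
\]
and the last claim follows from the properness of the action.
\end{proof}

\begin{lemma}\label{coef}
Let $f,h\in L^\infty(Z)$. Then
\begin{equation}\label{decay}
|B_s(\pi_s(g)f,h)|\le C_s\|f\|_\infty\|h\|_\infty e^{-\beta|g|},\qquad B_s(\pi_s(g)1,1)\ge e^{-\beta|g|},
\end{equation}
and
\begin{equation}\label{asym}
e^{\beta|g|}B_s(\pi_s(g)f,h)-I_sf(\xi_{g^{-1}})\,\overline{I_sh(\xi_g)}\to0\qquad\text{as }|g|\to\infty .
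\end{equation}
\end{lemma}

\begin{proof}
By the symmetry of the kernel, the substitution $\xi=g\eta$, and \eqref{der},
\begin{equation}\label{formula}
e^{\beta|g|}B_s(\pi_s(g)f,h)=\int_Z\rho(g^{-1}o,\eta)^{-2\beta}f(\eta)\,\overline{I_sh(g\eta)}\,d\nu(\eta).
\end{equation}
Since $2\beta<Q$, \eqref{rho} and \eqref{AR} show that the functions $\rho(g^{-1}o,\cdot)^{-2\beta}$, $g\in\Gamma$, are bounded in $L^q(Z)$ for some $q>1$. Together with $\rho\le1$ and $1\le I_s1\le C_s$, this gives \eqref{decay}.

By compactness, it suffices to prove \eqref{asym} along a sequence with $|g|\to\infty$, $\xi_g\to a$, and $\xi_{g^{-1}}\to b$. Let $\eta\neq b$. Then $\rho(g^{-1}o,\eta)\to d(b,\eta)>0$, so $\rho(go,g\eta)\to0$ by \eqref{der}, and therefore $g\eta\to a$. As $I_sh$ is continuous, Vitali's convergence theorem shows that \eqref{formula} tends to $I_sf(b)\overline{I_sh(a)}$. Since $I_sf$ is continuous as well, \eqref{asym} follows.
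\end{proof}

\subsection{Averages over spheres}

The passage from $L^\infty(Z)$ to $\cH_s$ in the next proof is a classical device for symmetrizable operators; see \cite{L54}.

\begin{lemma}\label{avg}
If $|c_g|\le1$ for all $g\in S_n$, then $T:=\sum_{g\in S_n}c_g\pi_s(g)$ has norm at most $C_se^{(Q-\beta)n}$ on $\cH_s$.
\end{lemma}

\begin{proof}
By \eqref{der}, $\pi_s(g)1=e^{-(\frac Q2+s)|g|}\rho(go,\cdot)^{-Q-2s}$. We use \eqref{rho}, replace each term by its average over $B(\xi_g,e^{-n})$, and apply the bounded overlap and \eqref{tail}. For $\xi\in Z$ this gives
\[
\sum_{g\in S_n}\pi_s(g)1(\xi)\le Ce^{-(\frac Q2+s)n}\,e^{Qn}\int_Z\big(e^{-n}+d(\xi,\eta)\big)^{-Q-2s}d\nu(\eta)\le C_se^{(Q-\beta)n}=:M.
\]
Hence $T$ has norm at most $M$ on $L^\infty(Z)$. The same holds for its adjoint in $\cH_s$, which is $T^*=\sum_{g\in S_n}\overline{c_g}\,\pi_s(g^{-1})$, because $S_n$ is symmetric. Let $f\in L^\infty(Z)$ with $B_s(f,f)=1$. By the spectral theorem and Jensen's inequality, for every integer $l\ge1$,
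\[
B_s(T^*Tf,f)^l\le B_s((T^*T)^lf,f)\le C_sM^{2l}\|f\|^2_\infty .
\]
Taking $l$-th roots and letting $l\to\infty$, we get $\|Tf\|_{\cH_s}\le M$. The claim follows from \eqref{inj}.
\end{proof}

For $w\in C(Z\times Z)$, define
\[
T_n^w:=e^{-Qn}\sum_{g\in S_n}w(\xi_g,\xi_{g^{-1}})\,e^{\beta|g|}\,\pi_s(g).
\]

\begin{proposition}\label{limit}
There are a sequence $n_i\to\infty$ and a finite positive measure $\omega\ne0$ on $Z\times Z$, both of whose marginals are bounded by $C\nu$, such that
\begin{equation}\label{lim}
\lim_{i\to\infty}B_s(T^w_{n_i}f,h)=\int_{Z\times Z}w(a,b)\,I_sf(b)\,\overline{I_sh(a)}\,d\omega(a,b)
\end{equation}
for all $w\in C(Z\times Z)$ and $f,h\in\cH_s$.
\end{proposition}

\begin{proof}
Let $\omega_n$ be the measure that gives mass $e^{-Qn}$ to $(\xi_g,\xi_{g^{-1}})$ for each $g\in S_n$. Its total mass lies in $[c,C]$, so a subsequence converges weakly to some $\omega\neq0$. For continuous $\varphi\ge0$, Lemma~\ref{shadow} and uniform continuity give
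\[
e^{-Qn}\sum_{g\in S_n}\varphi(\xi_g)\le C\int_Z\varphi\,d\nu+o(1).
\]
This bounds the first marginal, and the second one is equal to it because $S_n$ is symmetric.

For $f,h\in L^\infty(Z)$, \eqref{lim} follows from \eqref{asym}. The operators $T_n^w$ are uniformly bounded on $\cH_s$ by Lemma~\ref{avg}. The right-hand side of \eqref{lim} is well defined and bounded by $C\|w\|_\infty\|I_sf\|\|I_sh\|$, by the Cauchy--Schwarz inequality and the bound on the marginals. Hence \eqref{lim} extends to all $f,h\in\cH_s$ by \eqref{inj}.
\end{proof}

We now have all the ingredients for our main result.

\begin{proof}[Proof of Theorem~\ref{main}]
Positivity and unitarity have already been shown.

(i) Suppose that $V\subset\cH_s$ is a closed invariant subspace with $V\ne\{0\}$ and $V^\perp\ne\{0\}$. Choose countable dense sets $\{f_k\}\subset V$ and $\{h_l\}\subset V^\perp$, and let
\[
F:=\bigcup_k\{I_sf_k\ne0\},\qquad G:=\bigcup_l\{I_sh_l\neq0\}.
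\]
By \eqref{inj}, $\nu(F)>0$, and $I_sf=0$ almost everywhere outside $F$ for every $f\in V$. Since $I_s\pi_s(g)f_k=\pi_{-s}(g)I_sf_k$, it follows that $gF\subset F$ up to a null set, for all $g\in\Gamma$. By ergodicity, $\nu(F)=1$. In the same way, $\nu(G)=1$. As the marginals of $\omega$ are absolutely continuous, $G\times F$ has full $\omega$-measure.

On the other hand, $B_s(T_n^wf_k,h_l)=0$ for all $n,w,k,l$. By \eqref{lim}, $I_sf_k(b)\overline{I_sh_l(a)}=0$ for $\omega$-almost every $(a,b)$. Hence $\omega(G\times F)=0$, which contradicts $\omega\neq0$.

(ii) The bounds for $\Phi_s$ follow from \eqref{decay}. Let $\sigma_n$ be the uniform probability measure on $S_n$. Then $\|\pi_s(\sigma_n)\|\ge C_s^{-1}e^{-\beta n}$. Hyperbolic groups have the rapid decay property \cite{J90,H88}, namely, $\|\lambda(\sigma)\|\le C(1+n)^C\|\sigma\|_{\ell^2}$ for $\sigma$ supported in $\{|g|\le n\}$. Thus $\|\lambda(\sigma_n)\|\le C(1+n)^Ce^{-Qn/2}$. Since $\beta<Q/2$,
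\begin{equation}\label{nontemp}
\|\pi_s(\sigma_n)\|>\|\lambda(\sigma_n)\|\qquad\text{for large }n,
\end{equation}
so $\pi_s$ is not tempered.

(iii) Let $\vartheta_s:=m_s/B_s(1,1)$. By \eqref{mu}, $0\le\vartheta_s\le C$, $\int_Z\vartheta_s\,d\nu=1$, and $B_s(1,1)\ge c/s$. For Lipschitz $f$ and $h$ we have $|\cE_s(f,h)|\le C\operatorname{Lip}(f)\operatorname{Lip}(h)$, and so \eqref{exp} gives
\begin{equation}\label{order0}
\Big|\frac{B_s(f,h)}{B_s(1,1)}-\int_Z\vartheta_sf\,\overline h\,d\nu\Big|\le Cs\operatorname{Lip}(f)\operatorname{Lip}(h).
\end{equation}
For fixed $g$ and $f$, the functions $\pi_s(g)f$ are uniformly Lipschitz and converge uniformly to $\pi_0(g)f$ as $s\to0^+$. Let $\vartheta$ be a weak-$*$ limit point of $\vartheta_s$ in $L^\infty(Z)$. Passing to the limit in \eqref{law} by means of \eqref{order0}, we find
\[
\int_Z\vartheta f\,d\nu=\int_Z\vartheta\;\pi_0(g)f\;\pi_0(g)1\,d\nu=\int_Z(\vartheta\circ g)f\,d\nu .
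\]
Thus $\vartheta$ is invariant, and $\vartheta=1$ by ergodicity. Hence $\vartheta_s\to1$ in the weak-$*$ sense, and the claim follows from \eqref{order0} applied to $\pi_s(g)f$ and $h$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{pd:cor}]
Let $p_0:=Q/(\frac Q2-s_0)$ and take $\Phi_s$ with $s=\frac Q2-\frac Qp$. By Theorem~\ref{main}(ii), $\sum_{g\in S_n}\Phi_s(g)^q$ is comparable to $e^{Qn(1-q/p)}$, which is summable exactly when $q>p$.
\end{proof}

\begin{remark}\label{T:rmk}
\emph{Formula \eqref{formula} and the bounds \eqref{decay} hold for every $s\in(0,Q/2)$. They show that $\Phi_s$ vanishes at infinity and that $\Phi_s\to1$ pointwise as $s\to Q/2$. If $B_s$ were positive semidefinite along a sequence $s\to Q/2$, then $\Gamma$ would have the Haagerup property. Therefore, for a group with property (T), positivity fails on a whole interval ending at $Q/2$.}
\end{remark}

\section{Compact operators and rigidity}\label{rig:sec}

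\begin{proof}[Proof of Theorem~\ref{cpt}]
Let $[T]$ denote the class of a bounded operator $T$ on $\cH_s$ in the Calkin algebra. By Proposition~\ref{comm}, $\varphi\mapsto[M_\varphi]$ is a unital $*$-homomorphism on the algebra of Lipschitz functions. For $\varepsilon>0$, the real function $\psi:=(\|\varphi\|_\infty^2+\varepsilon-|\varphi|^2)^{1/2}$ is Lipschitz and
\[
[M_\varphi]^*[M_\varphi]+[M_\psi]^*[M_\psi]=\|\varphi\|_\infty^2+\varepsilon .
\]
Hence $\|[M_\varphi]\|\le\|\varphi\|_\infty$, and the homomorphism extends to $C(Z)$. Moreover,
\[
\pi_s(g)M_\varphi\pi_s(g)^{-1}=M_{\varphi\circ g^{-1}}.
\]
Together with the unitaries $[\pi_s(g)]$, we thus have a covariant representation of $(C(Z),\Gamma)$ in the Calkin algebra. The action of a hyperbolic group on its boundary is amenable \cite{A94}, so the full and the reduced crossed products of $C(Z)$ by $\Gamma$ coincide \cite{BO08}. The norm of $\sigma\in\mathbb C[\Gamma]$ in the reduced crossed product is $\|\lambda(\sigma)\|$. This proves \eqref{ess}.

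By \eqref{ess} and \eqref{nontemp}, the map $T\mapsto[T]$ is not isometric on $C^*_{\pi_s}(\Gamma)$, and so it is not injective there. An irreducible $C^*$-algebra of operators that contains a nonzero compact operator contains all of them \cite[\S4.1]{D77}. Thus $\cK(\cH_s)\subset C^*_{\pi_s}(\Gamma)$.

By \eqref{ess}, $C^*_{\pi_s}(\Gamma)/\cK(\cH_s)$ is a quotient of $C^*_r(\Gamma)$. It is nonzero, since $\cH_s$ is infinite dimensional. If $\Gamma$ has no nontrivial finite normal subgroup, then $C^*_r(\Gamma)$ is simple \cite{DGO17}, and the last claim follows.
\end{proof}

For the last proof, let $\ell(g):=Q|g|$ and $\ell'(g):=Q'|g|'$ be the normalized lengths of two models. We need two known results. The first is the theorem of Cantrell and Tanaka \cite{CT21} on the \emph{Manhattan curve}, which is the boundary of the convex set
\[
\Omega:=\Big\{(a,b)\in\mathbb R^2:\sum_{g\in\Gamma}e^{-a\ell(g)-b\ell'(g)}<\infty\Big\}.
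\]
It states that this curve is strictly convex unless $\ell-\kappa\ell'$ is bounded for some $\kappa>0$. The second is that the diagonal action of $\Gamma$ on $(Z\times Z,\nu\times\nu)$ is ergodic \cite{BF17}.

\begin{proof}[Proof of Theorem~\ref{rigid}]
It is clear that (b) implies (a).

Assume (a). Then $\pi'_{s'}$ defines an irreducible representation of $C^*_{\pi_s}(\Gamma)$. If it vanished on $\cK(\cH_s)$, then it would be tempered by \eqref{ess}, contrary to Theorem~\ref{main}(ii). An irreducible representation of $C^*_{\pi_s}(\Gamma)$ that does not vanish on $\cK(\cH_s)$ is equivalent to the identity representation \cite[\S4.1]{D77}. This gives (b).

Assume (b), and let $t:=\beta/Q$ and $t':=\beta'/Q'$, which belong to $(0,\frac12)$. By Proposition~\ref{limit} with $w=1$, the operators $T^1_{n_i}$ converge weakly. The limit is not zero, as we see by taking $f=h=1$ in \eqref{lim}. By (b), the operators
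\[
e^{-Qn_i}\sum_{g\in S_{n_i}}e^{\beta|g|}\pi'_{s'}(g)
\]
also converge weakly to a nonzero operator on $\cH'_{s'}$. By \eqref{inj}, some coefficient of this limit with respect to two bounded functions on $Z'$ is nonzero. The upper bound in \eqref{decay} for the model $X'$ then shows that
\[
\liminf_{i\to\infty}\sum_{g\in S_{n_i}}e^{-(Q-\beta)|g|-\beta'|g|'}>0,\qquad\text{and hence}\qquad(1-t,t')\notin\Omega .
\]
By (F2), the series $\sum e^{-u\ell}$ and $\sum e^{-u\ell'}$ converge exactly for $u>1$. By H\"older's inequality, $\Omega$ contains every $(a,b)$ with $a,b>0$ and $a+b>1$. Therefore $t'\le t$. Exchanging the two models gives $t=t'$, that is, $s/Q=s'/Q'$.

The Manhattan curve passes through $(1,0)$ and $(0,1)$. If it were strictly convex, the point $(1-t,t)$ would lie in the interior of $\Omega$, which we have excluded. Hence $\ell-\kappa\ell'$ is bounded for some $\kappa>0$. Since both lengths have growth rate $1$, we have $\kappa=1$, and (c) holds.

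Finally, assume (c), and identify both $Z$ and $Z'$ with the boundary of $\Gamma$. The normalized Gromov products differ by a bounded amount, so $d^Q$ and $d'^{Q'}$ are comparable. Consequently, the Hausdorff measures satisfy $d\nu'=\chi\,d\nu$, where $\chi$ is bounded above and away from zero. By \eqref{mob}, the measures $d^{-2Q}\,\nu\times\nu$ and $d'^{-2Q'}\,\nu'\times\nu'$ are $\Gamma$-invariant. By the ergodicity of $\nu\times\nu$, their ratio is a constant $\kappa_0>0$, that is,
\begin{equation}\label{ratio}
\chi(\xi)\chi(\eta)\,d'(\xi,\eta)^{-2Q'}=\kappa_0\,d(\xi,\eta)^{-2Q}\qquad\text{almost everywhere.}
\end{equation}
Let $\gamma:=\frac12+\frac sQ=\frac12+\frac{s'}{Q'}$ and $Uf:=\chi^{-\gamma}f$. We have $\pi_s(g)f=(dg_*\nu/d\nu)^\gamma\,f\circ g^{-1}$, and the same formula holds for $\pi'_{s'}$ with $\nu'$ in place of $\nu$. Hence $U\pi_s(g)=\pi'_{s'}(g)U$. Raising \eqref{ratio} to the power $1-\gamma$ gives
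\[
B'_{s'}(Uf,Uf)=\kappa_0^{1-\gamma}B_s(f,f).
\]
Since $U$ is a bijection from $L^2(\nu)$ onto $L^2(\nu')$, a multiple of $U$ extends to a unitary equivalence. This proves (b).
\end{proof}

\end{document}
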